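\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\He}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sL}{\mathscr L}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\graph}{graph}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[teo]{Definition}
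\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rademacher's theorem for intrinsic graphs]{Rademacher's theorem for intrinsic graphs: hypoellipticity and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Rademacher theorem for intrinsic graphs with small Lipschitz constant, in any homogeneous group and any codimension, assuming that an explicit linear differential operator is hypoelliptic. For abelian normal targets this condition is necessary and sufficient, with no restriction on the constant. We then show that no algorithm decides whether Rademacher's theorem holds for a given splitting of a stratified group, even in bounded step.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Intrinsic graphs are the basic model of a submanifold in the Geometric Measure Theory of homogeneous groups. If $(\W,\V)$ is a couple of complementary subgroups of a homogeneous group $\G$, the intrinsic graph of $\phi:A\subset\W\to\V$ is the image of the map $\Phi(w)=w\phi(w)$. Corni and Magnani \cite{CM} computed the spherical measure of such a graph, in every group and every codimension, when $\phi$ has a continuous intrinsic differential. In Euclidean space, Rademacher's theorem carries this kind of calculus from $C^1$ graphs to Lipschitz graphs. Deciding when the same is possible for the intrinsic Lipschitz graphs of Franchi, Serapioni and Serra Cassano \cite{FSSC06,FS} is one of the main problems of the subject.

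We say that $(\W,\V)$ has the \emph{Rademacher property} if every intrinsic Lipschitz map from an open subset of $\W$ to $\V$ is intrinsically differentiable almost everywhere. This is known in codimension one for groups of step two and of type $\star$ \cite{FSSC11,FMS}, for all couples in Heisenberg groups \cite{Vit}, and for stratified groups when $\V$ is normal \cite{AM}. Very recently Verzellesi \cite{Ver} proved the blow-up theorem for sets of finite perimeter in all stratified groups, which applies to the sets bounded by graphs of codimension one. On the other hand, Julia, Nicolussi Golo and Vittone \cite{JNGV} found nowhere differentiable intrinsic Lipschitz graphs, already in $\He^1\times\R$. Two questions are thus left open: which mechanism governs differentiability for a general couple, and whether the couples with the Rademacher property can be recognized from their structure constants.

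Our answer to the first question uses a linear operator. We identify each group with its Lie algebra and write $W_i$, $V_j$ for the layers of $\W$, $\V$. The adjoint action of $\W$ on the vector space $\G/\W\simeq\V$ is denoted by $\rho$. For $u:\W\to\V$ we set
\begin{equation}\label{eq:D}
\cD u=\big(Yu_j+\rho(Y)u_{j-i}\big)_{Y\in W_i,\ j\ge i},
\end{equation}
where $Y$ acts as a left invariant vector field, $u_j$ is the component of $u$ in $V_j$, and $u_0=0$. We call the couple \emph{hypoelliptic} if every distribution $u$ is smooth wherever $\cD u$ is smooth. This can be checked through the Rockland condition (Definition~\ref{def:rock}).

\begin{teo}[Rademacher theorem]\label{teo:rad}
Let $(\W,\V)$ be a hypoelliptic couple of complementary subgroups of a homogeneous group. There exists $\ep_0>0$ such that every intrinsic $\ep_0$-Lipschitz map from an open subset of $\W$ to $\V$ is intrinsically differentiable almost everywhere.
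\end{teo}

The step and the codimension are arbitrary, neither subgroup has to be normal, and neither $\G$ nor $\W$ has to be stratified. The graph may therefore contain no rectifiable curve at all. As a consequence, the area formula of \cite{CM} extends to these graphs (Corollary~\ref{cor:area}).

The proof smooths the graph at all scales in a left invariant way. By the Maurer--Cartan equation, the change of the graded part of the tangent space from one scale to the next is a divergence plus a quadratic error. Hypoellipticity allows us to absorb the error. The outcome is a Carleson estimate (Proposition~\ref{prop:carl}), in the spirit of Dorronsoro's theorem \cite{Dor} and of its version for hypersurfaces of Heisenberg groups \cite{CLY}.

When $\V$ is abelian and normal, the hypothesis of Theorem~\ref{teo:rad} is exactly the right one.

\begin{teo}[Characterization]\label{teo:char}
If $\V$ is abelian and normal, the following conditions are equivalent:
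\begin{itemize}
\item[(i)] $(\W,\V)$ has the Rademacher property;
\item[(ii)] $(\W,\V)$ satisfies the Rockland condition;
\item[(iii)] $(\W,\V)$ is hypoelliptic.
\end{itemize}
If they fail, there are nowhere intrinsically differentiable maps $\W\to\V$ with arbitrarily small intrinsic Lipschitz constant.
\end{teo}

In this language the examples of \cite{JNGV} come from one-dimensional representations of $\W$. Theorem~\ref{teo:char} shows that infinite dimensional representations also obstruct differentiability. One might hope that such obstructions disappear when the ambient group is stratified. The next theorem shows that they do not.

\begin{teo}[Rigid embedding]\label{teo:emb}
Let $(\W,\V)$ be a couple of complementary subgroups of a homogeneous group $\K$ of step $\iota$. Let $k\ge2$ be such that $W_i=\{0\}$ for $i>k$, and let $\A=\R^{k+1}$ have degree one. There exist a stratified group $\G\supset\A\times\K$ of step at most $1+k(\iota-1)$ and a subgroup $\V'\supset\V$ complementary to $\W'=\A\times\W$, such that every intrinsic Lipschitz graph over a connected open subset of $\W'$ lies in a left coset of $\A\times\K$.
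\end{teo}

It follows that the Rademacher problem in stratified groups contains the hypoellipticity problem for homogeneous operators.

\begin{cor}\label{cor:univ}
For every left invariant homogeneous differential operator $\mathcal L$ of positive degree on a homogeneous group, there is an explicit couple of complementary subgroups of a stratified group that has the Rademacher property if and only if $\mathcal L$ is hypoelliptic.
\end{cor}

Graphs with large Lipschitz constant can be tangent to any subgroup complementary to $\V$, and the operator \eqref{eq:D} changes with this subgroup. We exploit this fact to answer the second question in the negative. Here $\N=\{0,1,2,\dots\}$.

\begin{teo}[Undecidability]\label{teo:und}
From a finite system of polynomial equations with integer coefficients one can compute a stratified group of step at most $17$ and a couple of complementary subgroups, all given by rational data, with the following properties.
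\begin{itemize}
\item[(i)] If the system has no solution over $\N$, the couple has the Rademacher property.
\item[(ii)] If the system has a solution over $\N$, there is an entire intrinsic Lipschitz graph that is nowhere intrinsically differentiable.
\end{itemize}
Consequently, no algorithm decides whether a given couple of complementary subgroups of a stratified group has the Rademacher property.
\end{teo}

Thus no effectively checkable algebraic condition, such as those in \cite{FMS,AM,JNGV}, can characterize the Rademacher property. Moreover, if ZFC is consistent, there is a splitting of a stratified group for which Rademacher's theorem is true but not provable in ZFC. The integers enter through the exceptional parameters of the Folland--Stein operators \cite{FoS}. The idea of encoding Diophantine equations by commuting operators with integer spectrum is known from the theory of power series solutions, see \cite{DL}.

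We point out the limits of these results. All maps are defined on open sets. Hypoellipticity is not necessary for general couples: it fails for a vertical plane of $\He^1$, where the Rademacher property holds \cite{FSSC11}. The smallness of the constant in Theorem~\ref{teo:rad} cannot be dropped (Remark~\ref{rem:small}). Finally, the graphs of Theorem~\ref{teo:und} have large codimension, and we have not tried to minimize the step.

\section{Basic facts on homogeneous groups and intrinsic graphs}

We refer to \cite{CM,FS} for the material of this section. A \emph{homogeneous group} of step $\iota$ is a real Lie algebra $\G$, graded in degrees $1,\dots,\iota$, with the Baker--Campbell--Hausdorff product, the dilations $\delta_rx=\sum_jr^jx_j$ and a homogeneous distance $d$. Some layers may be trivial. The group is \emph{stratified} if the first layer generates the algebra. We fix a Euclidean norm $|\cdot|$, so that $\|x\|=d(x,0)$ is comparable to $\max_j|x_j|^{1/j}$. Degrees of polynomials and of differential operators refer to the dilations, while $C^k$ norms are Euclidean.

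Two homogeneous subgroups are \emph{complementary} if $\G=\W\V$ and $\W\cap\V=\{0\}$, or equivalently if $\G=\W\oplus\V$. We write
\[
x=\pi_\W(x)\pi_\V(x)=x^\W+x^\V
\]
for the group decomposition and the linear one. Then $\rho(Y)v=[Y,v]^\V$. The projections $\pi_\W,\pi_\V$ are polynomial and commute with dilations, and $\|x\|$ is comparable to $\|\pi_\W(x)\|+\|\pi_\V(x)\|$. The formula $\sigma_x(w)=\pi_\W(xw)$ defines an action of $\G$ on $\W$ that preserves Lebesgue measure \cite[Lemma~2.20]{FS}. We set $B_r=\{w\in\W:\|w\|<r\}$ and denote by $M$ the Hausdorff dimension of $\W$.

Let $A\subset\W$ be open and let $\phi:A\to\V$. For $x\in\G$ and $r>0$, the set $\delta_{1/r}(x^{-1}\graph\phi)$ is the intrinsic graph of
\begin{equation}\label{eq:transl}
\phi_{x,r}(h)=\delta_{1/r}\big(\pi_\V(x\,\delta_rh)^{-1}\phi(\sigma_x\delta_rh)\big).
\end{equation}

\begin{deff}
The map $\phi$ is \emph{intrinsic $L$-Lipschitz} if $\|\phi_{\Phi(w),1}(h)\|\le L\|h\|$ whenever the left-hand side is defined. It is \emph{intrinsically differentiable} at $w$ if the \emph{blow-ups} $\phi_{\Phi(w),r}$ converge locally uniformly, as $r\to0$, to a map whose graph is a homogeneous subgroup.
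\end{deff}

Suppose that $\phi$ is intrinsic $L$-Lipschitz and that $w'=\sigma_{\Phi(w)}(h)$. Since $\Phi(w)^{-1}\Phi(w')=h\,\phi_{\Phi(w),1}(h)$, we have
\begin{equation}\label{eq:dist}
(1-L)\|h\|\le d(\Phi(w),\Phi(w'))\le(1+L)\|h\|.
\end{equation}
The point $h$ depends polynomially on $\Phi(w)$ and $w'$, and vanishes for $w'=w$. Hence, if $W_i=\{0\}$ for $i>k$, on bounded sets we get
\begin{equation}\label{eq:holder}
d(\Phi(w),\Phi(w'))\le C|w-w'|^{1/k}.
\end{equation}
In particular the blow-ups are precompact for locally uniform convergence.

We set $Q(w,r)=\sigma_{\Phi(w)}(B_r)$, which has measure $r^M|B_1|$. If $L\le1/10$, then \eqref{eq:dist} shows that these sets are comparable to the balls of the distance $d(\Phi(w),\Phi(w'))$. Thus Lebesgue measure is locally Ahlfors regular for this distance. Moreover, as long as the sets lie in $A$,
\begin{equation}\label{eq:Q}
w'\in Q(w,r)\quad\Longrightarrow\quad w\in Q(w',2r)\ \text{ and }\ Q(w',r')\subset Q(w,2r+2r').
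\end{equation}

\section{The linearized operator and the slope of a smooth graph}

\subsection{The Rockland condition}
An element $a\in\Hom(\W,\V)$ has blocks $a_{ji}:W_i\to V_j$. We write $a=a^-+a^0+a^+$, collecting the blocks with $j<i$, $j=i$ and $j>i$, respectively. For $u:\W\to\V$ we define $\nabla u$, with values in $\Hom(\W,\V)$, by
\[
\nabla u(Y)=Yu+\rho(Y)u.
\]
Then $\cD u=(\nabla u)^0+(\nabla u)^+$. If $\pi$ is a unitary representation of $\W$ with space of smooth vectors $\mathcal H^\infty_\pi$, we obtain an operator $\pi(\cD)$ on $\mathcal H_\pi^\infty\otimes_\R\V$ by replacing each derivative $Y$ with $\pi(Y)$.

\begin{deff}\label{def:rock}
The couple $(\W,\V)$ satisfies the \emph{Rockland condition} if $\pi(\cD)$ is injective for every nontrivial irreducible unitary representation $\pi$ of $\W$.
\end{deff}

If $\V$ is a complex $\W$-module, passing to conjugate representations shows that one may equivalently use $\mathcal H_\pi^\infty\otimes_\C\V$. We need the following known results.

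\begin{teo}[\cite{Roc,HN,DH}]\label{teo:HN}
A scalar left invariant homogeneous differential operator on a homogeneous group is hypoelliptic if and only if it is injective on the smooth vectors of every nontrivial irreducible unitary representation. A couple satisfying the Rockland condition is hypoelliptic.
\end{teo}

The second statement is a case of the graded version of \cite[Theorem~A]{DH}, described in \cite[Section~1.2]{DH}: a graded Rockland operator between filtered vector bundles has a left parametrix and is hypoelliptic. Indeed, if $V_j$ is placed in degree $-j$ and $\Hom(W_i,V_j)$ in degree $i-j$, then $\cD$ has graded order zero and coincides with its graded principal symbol. The second statement is not used in the proofs of Theorems~\ref{teo:rad}, \ref{teo:emb} and \ref{teo:und}.

For example, the Rockland condition holds when $\W$ is stratified, because the lowest nonzero component of a vector in the kernel of $\pi(\cD)$ would be annihilated by $W_1$. Examples with $W_1=\{0\}$ appear in Section~\ref{sect:app}.

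\subsection{Slopes}
Let $\psi$ be a smooth map from an open subset of $\W$ to $\V$, with graph map $\Psi$, and let $\omega=\Psi^{-1}d\Psi$ be the pull-back of the Maurer--Cartan form. For a left invariant field $Z$ on $\W$ we have
\[
\omega(Z)=\Ad_{\psi^{-1}}Z+\psi^{-1}Z\psi,
\]
and the last term lies in $\V$. The map $Z\mapsto\omega(Z)^\W$ is unipotent, with inverse $Y\mapsto(\Ad_\psi Y)^\W$. Hence there are unique vector fields $D_Y$, for $Y\in\W$, and a unique function $a=a[\psi]$ with values in $\Hom(\W,\V)$ such that
\[
\omega(D_Y)=Y+aY.
\]
We call $a[\psi]$ the \emph{slope} of $\psi$. The $D_Y$ are the projected vector fields used in \cite{CM}.

These formulas express $a[\psi]$ as a polynomial in $\psi$ and its first left invariant derivatives, with no constant term and with linear part $\nabla\psi$. Therefore, on a fixed ball and for $C^1$ norms at most one,
\begin{equation}\label{eq:lin}
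|a[\psi]-a[\psi']-\nabla(\psi-\psi')|\le C(\|\psi\|_{C^1}+\|\psi'\|_{C^1})\|\psi-\psi'\|_{C^1}.
\end{equation}
The form $\omega$ of $\psi_{x,r}$ is the pull-back of $\delta_{1/r}\omega$ by $\sigma_x\delta_r$. Hence
\begin{equation}\label{eq:scale}
a_{ji}[\psi_{x,r}]=r^{i-j}\,a_{ji}[\psi]\circ\sigma_x\delta_r .
\end{equation}

The next identity is the algebraic core of Theorem~\ref{teo:rad}.

\begin{lem}[Variation of the slope]\label{lem:var}
Let $\psi_t$ be a smooth family, let $a=a[\psi_t]$ and let $v=\psi_t^{-1}\partial_t\psi_t\in\V$. For $Y\in W_i$ we have
\begin{equation}\label{eq:var}
\partial_t(a^0Y)=\dv(v_iD_Y)+q(a,v)Y,
\end{equation}
where $q$ is a fixed polynomial map, linear in $v$ and vanishing when $a^-=0$. If $\psi_t$ is replaced by $(\psi_t)_{x,r}$, then $a^0$, $v_iD_Y$ and $q(a,v)$ are replaced by their pull-backs under $\sigma_x\delta_r$.
\end{lem}

\begin{proof}
We regard $\omega$ as a form in $(w,t)$, so that $\omega(\partial_t)=v$. It satisfies
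\begin{equation}\label{eq:MC}
X\omega(X')-X'\omega(X)-\omega([X,X'])+[\omega(X),\omega(X')]=0 .
\end{equation}
Let $\ell_a(x)=x^\V-ax^\W$. The form $\ell_a\circ\omega$ vanishes on vectors tangent to $\W$, such as $[\partial_t,D_Y]$. Taking $X=\partial_t$, $X'=D_Y$ and applying $\ell_a$, we get
\[
(\partial_ta)Y=D_Yv+\ell_a[Y+aY,v].
\]
Taking $X=D_Y$, $X'=D_Z$, we get $\omega([D_Y,D_Z])^\W=[Y+aY,Z+aZ]^\W$. The volume form of the coframe $\omega^\W$ is Lebesgue measure, by unipotence. Hence $\dv D_Y=-\tr(Z\mapsto[Y+aY,Z+aZ]^\W)$. This proves \eqref{eq:var} with
\[
q(a,v)Y=\big(\ell_a[Y+aY,v]\big)_i+v_i\tr\big(Z\mapsto[Y+aY,Z+aZ]^\W\big).
\]
If $a^-=0$, then $a$ and $\ell_a$ do not lower degrees, while brackets raise them. So both terms vanish. For the last claim we use \eqref{eq:scale} and observe that $v_i$ and $D_Y$ are multiplied by $r^{-i}$ and $r^i$, respectively.
\end{proof}

We denote by $\cP$ the finite dimensional vector space of polynomial maps $P:\W\to\V$ with $\deg P_j\le j$ for every $j$. It replaces the space of affine maps.

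\begin{lem}\label{lem:P}
Let $P\in\cP$. Then $P_{x,r}\in\cP$ for all $x,r$, and $\deg a_{ji}[P]\le j-i$. In particular $a^-[P]=0$ and $a^0[P]$ is constant. If moreover $P(0)=0$ and $a^+[P]=0$, then $\graph P$ is the homogeneous subgroup $\{Y+a^0[P]Y:Y\in\W\}$.
\end{lem}

\begin{proof}
Polynomial maps whose $j$-th component has degree at most $j$ are closed under composition and group products. So \eqref{eq:transl} gives the first claim. The maps $P_{0,r}$ remain bounded in $\cP$ as $r\to\infty$, and then \eqref{eq:scale} bounds the degree of $a_{ji}[P]$. Under the last assumptions $a=a^0$ is constant, and \eqref{eq:MC} shows that $\{Y+aY\}$ is a graded subalgebra. The graph of $P$ is a closed connected integral manifold of the foliation by its left cosets, and it contains $0$. Hence it is the leaf through $0$.
\end{proof}

\section{Rademacher theorem for hypoelliptic couples}

In this section $C$ denotes constants depending only on the couple and on the norms, and $\ep$ is small in terms of the same data. We fix $R\ge4$ such that $\sigma_{hv}(B_1)\subset B_R$ for all $h\in B_4$ and all $v\in\V$ with $|v|\le1$.

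Let $\sL_\ep$ be the class of intrinsic $\ep$-Lipschitz maps $\phi:B_\Lambda\to\V$ with $\phi(0)=0$. Each construction below involves a blow-up of $\phi$ only on a fixed ball. We take the constant $\Lambda$ so large that all of them make sense at every point of $B_{100}$ and every scale $r\le1$. For $w\in B_{100}$ and $k\in\N$ we set
\[
\phi^{w,k}=\phi_{\Phi(w),2^{-k}},\qquad \kappa_{w,k}=\sigma_{\Phi(w)}\circ\delta_{2^{-k}} .
\]
There is a constant $k_0$ such that $\phi^{w,k}$ restricts to an element of $\sL_\ep$ for $k\ge k_0$. We define
\begin{equation}\label{eq:beta}
\beta_k(w)=\min_{P\in\cP}\Big(\|\phi^{w,k}-P\|_{L^1(B_R)}+\|a^+[P]\|_{L^\infty(B_R)}\Big).
\end{equation}
The choice $P=0$ gives $\beta_k\le C\ep$, so every minimizer has norm at most $C\ep$.

\subsection{Invariant smoothing}
Fix $\chi\in C_c^\infty(B_1)$ such that $\int\chi p=p(0)$ for all polynomials $p$ of degree at most $\iota$. For a continuous map $\psi$ set
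\[
f_\psi(x,r)=\int\chi(h)\psi_{x,r}(h)\,dh=r^{-M}\int K\big(\delta_{1/r}(x^{-1}w\psi(w))\big)\,dw,
\]
where $K=(\chi\circ\pi_\W)\,\pi_\V$ is smooth. Let $P\in\cP$, $h\in\W$ and $v\in\V$. Lemma~\ref{lem:P} gives
\begin{equation}\label{eq:fP}
f_P(hv,r)=P_{hv,r}(0)=\delta_{1/r}(v^{-1}P(h)).
\end{equation}
If $\psi$ and $P$ are bounded by one on $B_R$, differentiation of the second integral gives
\begin{equation}\label{eq:fdiff}
\|f_\psi-f_P\|_{C^3}\le C_\tau\|\psi-P\|_{L^1(B_R)}\quad\text{on }\{(hv,r):h\in B_4,\ |v|\le1,\ \tau\le r\le1\}.
\end{equation}
In particular $f_0(z,1)=-z$ for $z\in\V$. If $|\psi|\le C\ep$ on $B_R$, then $z\mapsto z+f_\psi(z,1)$ is a contraction of the Euclidean unit ball of $\V$. So $f_\psi(\cdot,1)$ has a unique zero $z(\psi)$ in this ball, and $|z(\psi)|\le C\ep$. We define the \emph{smoothing of $\phi$ at scale $r$} by
\[
S_r\phi(w)=\phi(w)\,\delta_r\big(z(\phi_{\Phi(w),r})\big).
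\]
By construction $S_r\phi\to\phi$ as $r\to0$, and
\begin{equation}\label{eq:equiv}
f_\phi(wS_r\phi(w),r)=0,\qquad S_{r'}(\phi_{x,r})=(S_{rr'}\phi)_{x,r}.
\end{equation}

\begin{lem}\label{lem:smooth}
Let $0<\tau\le1/2$, let $\ep$ be small depending on $\tau$, and let $\phi\in\sL_\ep$. If $\psi=\phi^{w,k}$ and $P$ is a minimizer in \eqref{eq:beta}, then $S_r\psi(h)$ is smooth in $(h,r)$ and
\[
\|S_r\psi(h)-P(h)\|_{C^3(B_4\times[\tau,1])}\le C_\tau\beta_k(w).
\]
\end{lem}

\begin{proof}
By \eqref{eq:fP} and \eqref{eq:equiv}, the point $v=S_r\psi(h)$ solves
\[
v=P(h)\,\delta_r\big((f_\psi-f_P)(hv,r)\big),
\]
and $|v|\le C\ep$. By \eqref{eq:fdiff}, the right-hand side differs from $P(h)$ by a smooth function of $(h,v,r)$ whose $C^3$ norm is at most $C_\tau\beta_k(w)\le C_\tau\ep$. So it is a contraction in $v$, and the claim follows from the implicit function theorem.
\end{proof}

Set $A_k=a^0[S_{2^{-k}}\phi]$. Integrating \eqref{eq:var} along the family $S_r\phi$, from $r=2^{-k}$ to $r=2^{-k-1}$, we obtain
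\begin{equation}\label{eq:AFe}
A_{k+1}-A_k=\dv F_k+e_k .
\end{equation}
Here $F_k$ is the matrix valued vector field obtained by integrating the fields $v_iD_Y$, and $e_k$ is the integral of $q(a,v)$. For a function or a vector field $g$, let $\|g\|_{w,k}$ be the $C^1(B_4)$ norm of its pull-back by $\kappa_{w,k}$.

\begin{lem}\label{lem:est}
Let $\phi\in\sL_\ep$, $w\in B_{100}$, $k\in\N$, and let $P$ be a minimizer in \eqref{eq:beta}. Then
\begin{gather}
\|A_k\|_{w,k}\le C\ep,\qquad |A_k(w)-a^0[P]|\le C\beta_k(w),\label{eq:estA}\\
\|F_k\|_{w,k}+\|\dv F_k\|_{w,k}\le C\beta_k(w),\qquad\|e_k\|_{w,k}\le C\beta_k(w)^2,\label{eq:estF}\\
|S_{2^{-k}}\phi(w)-S_{2^{-k-1}}\phi(w)|+|a^+[S_{2^{-k}}\phi](w)|\le C2^{-k}\beta_k(w).\label{eq:estS}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{eq:equiv} and Lemma~\ref{lem:var}, the pull-backs in \eqref{eq:estA} and \eqref{eq:estF} are computed from the family $S_r\psi$, where $\psi=\phi^{w,k}$ and $1/2\le r\le1$. For this family Lemma~\ref{lem:smooth} gives
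\[
\|v\|_{C^2(B_4)}+\|a-a[P]\|_{C^1(B_4)}\le C\beta_k(w).
\]
Since $a^-[P]=0$, the form of $q$ gives $\|q(a,v)\|_{C^1}\le C\beta_k(w)^2$. This proves \eqref{eq:estA} and \eqref{eq:estF}. Moreover, $|S_1\psi(0)-S_{1/2}\psi(0)|$ and $|a^+[S_1\psi](0)|$ are at most $C\beta_k(w)$. Returning to $\phi$ by \eqref{eq:transl} and \eqref{eq:scale}, both quantities gain a factor $C2^{-k}$.
\end{proof}

For a function $\zeta$ on $B_1$ we introduce the averages
\[
T_l^\zeta g(w)=\int_{B_1}\zeta(h)\,g(\kappa_{w,l}h)\,dh,\qquad w\in B_1,
\]
and we write $\cA_l$ when $\zeta=1$. By \eqref{eq:Q} and Schur's test, the operators $\cA_l:L^2(B_4)\to L^2(B_1)$ are uniformly bounded.

\begin{lem}\label{lem:T}
Let $\zeta\in C^1_c(B_1)$ with $\|\zeta\|_{C^1}\le1$, and let $w\in B_1$.
\begin{itemize}
\item[(i)] If $k\le l$, then $|T^\zeta_lg(w)-g(w)\int\zeta|\le C2^{k-l}\|g\|_{w,k}$.
\item[(ii)] If $k\ge l$, then $|T_l^\zeta(\dv F_k)(w)|\le C2^{l-k}\cA_l\beta_k(w)$.
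\item[(iii)] If $\int\zeta=0$, then $\sum_l\|T_l^\zeta g\|_{L^2(B_1)}^2\le C\|g\|^2_{L^2(B_4)}$.
\end{itemize}
\end{lem}

\begin{proof}
Claim (i) follows from $\kappa_{w,l}=\kappa_{w,k}\circ\delta_{2^{k-l}}$.

The kernel of $T^\zeta_l$ is $t_{w,l}=2^{lM}\zeta\circ\kappa_{w,l}^{-1}$. We have $\kappa_{w,l}^{-1}\kappa_{w',l}=\sigma_x$ with $x=\delta_{2^l}(\Phi(w)^{-1}\Phi(w'))$, and $x$ is bounded if $\kappa_{w',l}(B_4)$ meets the support of $t_{w,l}$. Hence $\|t_{w,l}\|_{w',l}\le C2^{lM}$ for every $w'$. For $k\ge l$, this bound and \eqref{eq:estF} show that the derivative of $t_{w,l}$ along $F_k$ at $w'$ is at most $C2^{lM}2^{l-k}\beta_k(w')$. Integration by parts gives (ii).

For $l'\ge l$, the operator $T_l^\zeta(T^\zeta_{l'})^*$ has kernel $(T^\zeta_{l'}t_{w,l})(w')$. This kernel vanishes unless $d(\Phi(w),\Phi(w'))\le C2^{-l}$, and by (i) it is at most $C2^{l-l'}2^{lM}$. Schur's test bounds the norm of the operator by $C2^{l-l'}$. Therefore $\|\sum_l(T_l^\zeta)^*g_l\|_2^2\le C\sum_l\|g_l\|_2^2$, which is the dual form of (iii).
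\end{proof}

\subsection{Decay of flatness}
From now on the couple is hypoelliptic. This hypothesis is used only in the next lemma. We set
\[
b_l=\sum_{k\ge0}2^{-|k-l|/2}(\beta_k+\cA_l\beta_k).
\]
We also fix $\zeta_1,\zeta_2,\ldots\in C_c^\infty(B_1)$, with zero integral and $C^1$ norm at most one, such that every distribution on $B_1$ annihilating all of them is constant.

\begin{lem}[Decay]\label{lem:decay}
For every $\eta\in(0,1)$ there exist $m,N\in\N$ and $\ep_1>0$ such that $N2^{-N/2}\le\eta$ and every $\phi\in\sL_{\ep_1}$ satisfies
\begin{equation}\label{eq:decay}
\beta_m(0)\le\eta\,b_0(0)+N\max_{i\le N}\Big|\int\zeta_iA_N\Big|.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal K$ be the finite dimensional space of polynomial maps $\W\to\Hom(\W,\V)$ whose $(j,i)$ block has degree at most $j-i$. The space
\[
\mathcal X=\{u\in L^1(B_1,\V):\cD u\in\mathcal K\}
\]
is closed in $L^1$ and consists of smooth functions. By the closed graph theorem it embeds continuously in $C^\infty(B_1)$. For $u\in\mathcal X$ let $P^u\in\cP$ be the map whose $j$-th component is the Taylor polynomial of $u_j$ at $0$ of weighted degree $j$. Then there are $C_0$ and $r_0\in(0,1/R)$ such that
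\begin{equation}\label{eq:taylor}
\|(u-P^u)_{0,r}\|_{L^1(B_R)}\le C_0r\|u\|_{L^1(B_1)}\qquad\text{for }u\in\mathcal X,\ r\le r_0 .
\end{equation}
For $j>i$, the $(j,i)$ block of $\nabla(u-P^u)$ is a polynomial of degree at most $j-i$ which is $O(\|h\|^{j-i+1})$. Hence
\begin{equation}\label{eq:plus}
(\nabla P^u)^+=(\nabla u)^+ .
\end{equation}
We fix $m$ with $2^{-m}\le r_0$ and $C_02^{-m}<\eta$.

Suppose that no $N$ and $\ep_1$ work. Then for every large $n$ there is $\phi_n\in\sL_{\ep_n}$ violating \eqref{eq:decay} with $N=n$, where $\ep_n\to0$ as fast as we wish. Let $\gamma_n$ be the value of $b_0(0)$ for $\phi_n$. Since $\beta_m(0)\le2^{m/2}\gamma_n$, we have $0<\gamma_n\le C\ep_n$ and
\begin{equation}\label{eq:osc}
\Big|\int\zeta_i\,a^0[S_{2^{-n}}\phi_n]\Big|\le2^{m/2}\gamma_n/n\qquad\text{for }i\le n .
\end{equation}
Let $P_n$ be a minimizer for $\beta_0(0)$, and set
\[
u_n=(\phi_n-P_n)/\gamma_n,\qquad u_{n,k}=(S_{2^{-k}}\phi_n-P_n)/\gamma_n .
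\]
For fixed $k$, the sequence $u_{n,k}$ is bounded in $C^1(B_4)$ by Lemma~\ref{lem:smooth}. Summing \eqref{eq:estS} gives $\|u_n-u_{n,k}\|_{L^1(B_1)}\le C2^{-k/2}$. So, along a subsequence, $u_n$ and $u_{n,n}$ converge in $L^1(B_1)$ to the same function $u$, and $\|u\|_{L^1(B_1)}\le1$. By Lemma~\ref{lem:P} we may also assume that $a^+[P_n]/\gamma_n\to H\in\mathcal K$.

By \eqref{eq:lin} and Lemma~\ref{lem:smooth} with $\tau=2^{-n}$, on $B_1$ we have
\[
\Big|\frac{a[S_{2^{-n}}\phi_n]-a[P_n]}{\gamma_n}-\nabla u_{n,n}\Big|\le C_n\ep_n,
\]
where $C_n$ does not depend on $\ep_n$. We choose $\ep_n$ so that $C_n\ep_n\to0$. Then the quotient converges to $\nabla u$ as a distribution. By \eqref{eq:osc}, $(\nabla u)^0$ is constant. By \eqref{eq:estS}, $\|a^+[S_{2^{-n}}\phi_n]\|_{L^1(B_1)}\le C2^{-n/2}\gamma_n$, so $(\nabla u)^+=-H$. Thus $u\in\mathcal X$.

Finally let $P_n'=P_n+\gamma_nP^u\in\cP$. From \eqref{eq:lin} and \eqref{eq:plus} we get $a^+[P'_n]/\gamma_n\to H-H=0$. Also $(\phi_n-P_n')/\gamma_n\to u-P^u$ in $L^1(B_1)$. Using $(P_n')_{0,2^{-m}}$ in \eqref{eq:beta} and applying \eqref{eq:taylor}, we obtain
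\[
\limsup_{n\to\infty}\beta_m(0)/\gamma_n\le C_02^{-m}<\eta .
\]
This contradicts the choice of $\phi_n$.
\end{proof}

\subsection{The Carleson estimate}
We set
\begin{equation}\label{eq:g}
g_n=A_0+\sum_{k<n}\dv F_k=A_n-\sum_{k<n}e_k .
\end{equation}

\begin{prop}\label{prop:carl}
There exists $\ep_0>0$ such that, for $\ep\le\ep_0$ and $\phi\in\sL_\ep$,
\[
\sum_{k\ge0}\int_{B_1}(\beta_k^2+b_k^2)+\sup_n\int_{B_4}|g_n|^2\le C\ep^2 .
\]
\end{prop}

\begin{proof}
Define
\[
K_n=\ep^2+\sup_{\phi\in\sL_\ep}\sum_{k\le n}\int_{B_1}\beta_k^2 .
\]
Then $K_0\le C\ep^2$ and $K_{n+1}\le K_n+C\ep^2$. Let $w\in B_{20}$ and $l\in\N$. We cover $Q(w,20\cdot2^{-l})$ by a bounded number of sets $Q(w',2^{-l-k_0})$ and apply the definition of $K_n$ to the maps $\phi^{w',l+k_0}$. Using $\beta_k\le C\ep$ on the first $k_0$ scales, we get
\begin{equation}\label{eq:cover}
\sum_{k=l}^{l+n}\int_{Q(w,20\cdot2^{-l})}\beta_k^2\le C2^{-lM}K_n .
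\end{equation}
We combine this with the boundedness of $\cA_l$ and with $\beta_k\le C\ep$ for $k>n$, obtaining
\begin{equation}\label{eq:bl}
\sum_{l\le n}\int_{B_1}b_l^2\le C\sum_{l\le n}\sum_{k\ge0}2^{-|k-l|/2}\int_{B_4}\beta_k^2\le CK_n .
\end{equation}

\textbf{Claim 1:} $\int_{B_4}|g_n|^2\le C(\ep^2+K_n^2)$.

By \eqref{eq:Q} and \eqref{eq:estF}, we have $|e_k(w')|\le C\beta_k(w)^2$ for all $w\in Q(w',2^{-k})$. Averaging in $w$ and using Fubini's theorem and \eqref{eq:cover}, we get
\begin{align*}
\int_{B_4}\Big(\sum_{k<n}|e_k|\Big)^2&\le C\sum_{k<n}\int_{B_4}|e_k|\sum_{l=k}^n\beta_l^2\\
&\le C\sum_{k<n}\int_{B_{10}}\beta_k(w)^2\Big(2^{kM}\int_{Q(w,2^{1-k})}\sum_{l=k}^n\beta_l^2\Big)dw\le CK_n^2 .
\end{align*}
Since $|A_n|\le C\ep$, the claim follows from \eqref{eq:g}.

\textbf{Claim 2:} There is a constant $C_1$ such that $K_n\le C_1(\ep^2+K_n^2)$ for all $n$, provided that $\ep$ is small.

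Given $\eta$, take $m,N,\ep_1$ from Lemma~\ref{lem:decay}. Assume that $\ep\le\ep_1$ and $N2^{N/2}\ep\le\eta$, and let $k_0\le l\le n-N$. Applying the lemma to $\phi^{w,l}$ for $w\in B_1$, we obtain
\[
\beta_{l+m}\le\eta b_l+N\max_{i\le N}|T_l^{\zeta_i}A_{l+N}|\qquad\text{on }B_1 .
\]
By \eqref{eq:AFe},
\[
A_{l+N}=g_n-\sum_{l+N\le k<n}\dv F_k+\sum_{k<l+N}e_k .
\]
By Lemma~\ref{lem:T}(ii), the first sum contributes at most $C2^{-N/2}b_l$ to $|T_l^{\zeta_i}A_{l+N}|$. For $k\le l$, Lemma~\ref{lem:T}(i) and \eqref{eq:estF} give $|T_l^{\zeta_i}e_k|\le C\ep2^{k-l}\beta_k$. For $k>l$ we have $|T_l^{\zeta_i}e_k|\le C\ep\cA_l\beta_k$. So the second sum contributes at most $C2^{N/2}\ep b_l$. We conclude that
\[
\beta_{l+m}\le C\eta b_l+N\max_{i\le N}|T_l^{\zeta_i}g_n|,
\]
with $C$ independent of $\eta$. We square, integrate on $B_1$ and sum over $l$. At most $k_0+m+N$ indices $k\le n$ are not of the form $l+m$, and for these we use $\beta_k\le C\ep$. Then \eqref{eq:bl}, Lemma~\ref{lem:T}(iii) and Claim~1 give
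\[
K_n\le C\eta^2K_n+C_\eta(\ep^2+K_n^2).
\]
Fixing $\eta$ with $C\eta^2\le1/2$ proves Claim~2.

For small $\ep$ we have $K_0\le\ep$. If $K_n\le\ep$, then Claim~2 gives $K_n\le2C_1\ep^2$, hence $K_{n+1}\le(2C_1+C)\ep^2\le\ep$. By induction $K_n\le2C_1\ep^2$ for every $n$. Together with \eqref{eq:bl} and Claim~1, this concludes the proof.
\end{proof}

\subsection{Differentiability and area formula}

\begin{proof}[Proof of Theorem~\ref{teo:rad}]
After a translation and a dilation, it suffices to prove that every $\phi\in\sL_{\ep_0}$ is intrinsically differentiable almost everywhere in $B_1$. By Proposition~\ref{prop:carl}, almost everywhere in $B_1$ we have $\beta_k\to0$ and $b_k\to0$, and $\sum_ke_k$ converges absolutely. Moreover, a subsequence of $g_n$ converges weakly in $L^2(B_4)$ to some $g$.

Fix $\zeta\in C_c^\infty(B_1)$ with integral one. We apply Lemma~\ref{lem:T}(i) to $A_0$ and to $\dv F_k$ for $k<l$, and Lemma~\ref{lem:T}(ii) to $\dv F_k$ for $k\ge l$. This gives
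\[
|T_l^\zeta g_n-g_l|\le C(2^{-l}+b_l)\qquad\text{on }B_1,\text{ for }n\ge l .
\]
The same bound then holds with $g$ in place of $g_n$. By the Lebesgue differentiation theorem for doubling measures, $T_l^\zeta g\to g$ almost everywhere. Hence $g_l$ converges almost everywhere in $B_1$, and so does $A_l$ by \eqref{eq:g}.

Let $w$ be a point where $\beta_k(w)\to0$ and $A_k(w)\to A_\infty$. Let $P_k$ be minimizers for $\beta_k(w)$. Every subsequence has a further subsequence along which $P_k\to P\in\cP$ and $\phi^{w,k}$ converges uniformly on $B_R$. By \eqref{eq:beta} and \eqref{eq:estA}, the limit of $\phi^{w,k}$ is $P$, and
\[
P(0)=0,\qquad a^+[P]=0,\qquad a^0[P]=A_\infty .
\]
By Lemma~\ref{lem:P}, the graph of $P$ is the homogeneous subgroup $\{Y+A_\infty Y\}$, which does not depend on the subsequence. So $\phi^{w,k}\to P$ uniformly on $B_R$. Since $P$ commutes with dilations, $\phi_{\Phi(w),r}\to P$ locally uniformly as $r\to0$.
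\end{proof}

In the next statement $J\Phi$ is the intrinsic Jacobian and $\beta_d$ is the spherical factor of \cite{CM}. We write $\mathbb T_x$ for the tangent subgroup at $x$ and $\mathcal S^M$ for the spherical measure. Lebesgue measure on $\W$ is normalized by the fixed scalar product.

\begin{cor}[Area formula]\label{cor:area}
Let $\phi$ be as in Theorem~\ref{teo:rad}. For every Borel set $B\subset\graph\phi$ we have
\[
\int_{\Phi^{-1}(B)}J\Phi(w)\,dw=\int_B\beta_d(\mathbb T_x)\,d\mathcal S^M(x).
\]
\end{cor}

\begin{proof}
Let $\mu$ be the image of Lebesgue measure under $\Phi$. By \eqref{eq:dist} it is locally Ahlfors regular, so on the graph it has the same null sets as $\mathcal S^M$. The proof of the upper blow-up \cite[Theorem~1.1]{CM} uses the continuity of $d\phi$ only to pass to the limit in the weight $J\Phi$. With the weight $1$, it shows that the spherical Federer density of $\mu$ at $x=\Phi(w)$ is $\beta_d(\mathbb T_x)/J\Phi(w)$ at every point $w$ of intrinsic differentiability. The claim follows from Theorem~\ref{teo:rad} and the measure-theoretic area formula \cite[Theorem~5.7]{LM}, which represents $\mu$ as the integral of this density with respect to $\mathcal S^M$.
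\end{proof}

\section{Nowhere differentiable graphs}

In this section $\V$ is abelian and normal. We also write $\rho(h)=\Ad_h|_\V$ for the action of the group $\W$. The blow-ups depend linearly on $\phi$:
\begin{equation}\label{eq:Delta}
\phi_{\Phi(w),r}(h)=\delta_{1/r}\Delta_{\delta_rh}\phi(w),\qquad\text{where }\ \Delta_h\phi(w)=\phi(wh)-\rho(h)^{-1}\phi(w).
\end{equation}
We first turn a failure of the Rockland condition into a bounded solution that oscillates everywhere. The construction imitates a theta series, but does not require a lattice in $\W$.

\begin{lem}\label{lem:theta}
If the Rockland condition fails, there is a smooth map $\Theta:\W\to\V$ such that $\Theta$ and $\nabla\Theta$ are bounded, $\cD\Theta=0$, and
\begin{equation}\label{eq:nondeg}
\inf_{w\in\W}\sup_{h\in B_{R_0}}|\Delta_h\Theta(w)|>0\qquad\text{for some }R_0>0 .
\end{equation}
\end{lem}

\begin{proof}
Let $\pi(\cD)\xi=0$, with $\xi\ne0$ and $\pi$ nontrivial and irreducible. We use Kirillov's model \cite[Chapter~2 and Section~4.1]{CG}. There are a connected subgroup $\mathbb M$ and a unitary character $\lambda$ of $\mathbb M$ such that $\pi$ acts by right translations on functions satisfying $f(mw)=\lambda(m)f(w)$ for $m\in\mathbb M$. A weak Malcev basis through $\mathbb M$ gives a cross-section $\gamma(t)=(t_1X_1)\cdots(t_kX_k)$ of $\mathbb M\backslash\W$. The smooth vectors are the functions $f$ such that $f\circ\gamma$ is a Schwartz function on $\R^k$. The case $k=0$ is allowed.

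Define $t\cdot w$ by $\mathbb M\gamma(t)w=\mathbb M\gamma(t\cdot w)$. Each subgroup of the Malcev chain is normal in the next, so $(t\cdot w)_i-t_i$ depends only on $t_{i+1},\dots,t_k$ and $w$. Hence, for every $b>0$ and every $w$, the set $(b\mathbb Z^k)\cdot w$ has exactly one point in each translate of $[0,b)^k$. It follows that, for a smooth vector $f$ with values in $\V\otimes\C$, the series
\[
\Theta_f(w)=\operatorname{Re}\sum_{t\in b\mathbb Z^k}f(\gamma(t)w)
\]
defines a bounded smooth map with $Y\Theta_f=\Theta_{Yf}$. Thus $\Theta=\Theta_\xi$ solves $\cD\Theta=0$, and $\nabla\Theta$ is bounded.

The lowest nonzero component of $\xi$ is not an invariant vector. So there is $h_0$ such that $f=\Delta_{h_0}\xi\neq0$. Multiplying $\xi$ by $i$ if necessary, we find $w_0$ with $c=|\operatorname{Re}f(w_0)|>0$. Since $\mathbb M/\ker\lambda$ is compact, there is a compact set $K_b$ with the following property: for every $w$, some $t\in b\mathbb Z^k$ satisfies $\gamma(t)w\in(\ker\lambda)K_b$. Then $f(\gamma(t)wh)=f(w_0)$ for some $h\in K_b^{-1}w_0$. The other terms of $\Theta_f(wh)$ correspond to $b$-separated points of $\R^k$, at distance at least $b$ from the point $0\cdot w_0$. If $b$ was chosen large, their sum is at most $c/2$, whatever $w$ is. Hence $|\Delta_{h_0}\Theta(wh)|=|\Theta_f(wh)|\ge c/2$. The identity
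\[
\Delta_{hh_0}\Theta(w)=\Delta_{h_0}\Theta(wh)+\rho(h_0)^{-1}\Delta_h\Theta(w)
\]
now gives \eqref{eq:nondeg}.
\end{proof}

\begin{prop}\label{prop:weier}
If the Rockland condition fails, there is an intrinsic Lipschitz map $\phi:\W\to\V$ whose blow-ups converge at no point.
\end{prop}

\begin{proof}
Let $\Theta$ be given by Lemma~\ref{lem:theta}. We claim that
\begin{equation}\label{eq:two}
|(\Delta_h\Theta(w))_j|\le C\|h\|^j\min\{\|h\|,\|h\|^{-1}\}.
\end{equation}
The block of $\rho(h)^{\pm1}$ from $V_l$ to $V_j$ is $O(\|h\|^{j-l})$, and it vanishes for $l>j$. For $\|h\|\ge1$ the claim thus follows from the boundedness of $\Theta$. For $\|h\|\le1$ we write
\[
\rho(h)\Delta_h\Theta(w)=\int_0^1\rho(sh)\,\nabla\Theta|_{w(sh)}(h)\,ds .
\]
Since $\nabla\Theta=(\nabla\Theta)^-$ is bounded, the $l$-th component of $\nabla\Theta(h)$ is $O(\|h\|^{l+1})$. This proves \eqref{eq:two}.

Let $r_n=2^{-n^2}$ and define the Weierstrass-type series
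\[
\phi=\sum_{n\ge1}\delta_{r_n}\circ\Theta\circ\delta_{1/r_n}.
\]
By \eqref{eq:two}, the $n$-th term contributes at most $C\|h\|^j\min\{\|h\|/r_n,r_n/\|h\|\}$ to $|(\Delta_h\phi)_j|$. So $\phi$ is intrinsic Lipschitz. The same term contributes at most $C\min\{r/r_n,r_n/r\}$ to $\phi_{\Phi(w),r}$ on $B_{R_0}$. Hence, at every $w$, the blow-ups tend to zero along $r=\sqrt{r_nr_{n+1}}$. Along $r=r_n$, the contribution of the $n$-th term stays away from zero by \eqref{eq:nondeg}, while the sum of the others tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:char}]
By \eqref{eq:Delta}, multiplying $\phi$ by a small positive number makes its intrinsic Lipschitz constant arbitrarily small and does not change its points of intrinsic differentiability. So Theorem~\ref{teo:rad} gives (iii)$\Rightarrow$(i). Proposition~\ref{prop:weier} gives (i)$\Rightarrow$(ii) and the last claim. Theorem~\ref{teo:HN} gives (ii)$\Rightarrow$(iii).
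\end{proof}

\section{Rigid embedding into stratified groups}\label{sect:emb}

This section is devoted to the proof of Theorem~\ref{teo:emb}. We add generators of degree one to $\K$. Each new direction is tied to a direction of degree larger than $k$, and this prevents an intrinsic Lipschitz graph from moving along it.

\subsection{Construction of the group}
Let $\cR$ be the real polynomial ring in the variables $\xi_I$, for $I\subset\{1,\dots,k\}$. We give $\xi_I$ the degree $|I|-1$. We let the basis $\partial_0,\dots,\partial_k$ of $\A$ act on $\cR$ by the derivations
\[
\partial_0\xi_I=\begin{cases}1&I=\emptyset,\\0&I\ne\emptyset,\end{cases}\qquad
\partial_i\xi_I=\begin{cases}\xi_{I\cup\{i\}}&i\notin I,\\0&i\in I,\end{cases}\qquad1\le i\le k .
\]
They commute and raise the degree by one. Let $\cR_{<j}$ be the span of the monomials with fewer than $j$ factors, and let $\K_j$ be the layers of $\K$. We define the Lie algebra
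\[
\widehat\G=\A\ltimes\bigoplus_{j=1}^\iota\K_j\otimes\cR_{<j},\qquad[x\otimes p,x'\otimes p']=[x,x']\otimes pp' .
\]
It is graded by the total degree, which takes values between $1$ and $1+k(\iota-1)$. It contains $\A\times\K$, where $\K=\K\otimes1$. Let $\widehat\V$ consist of the elements of $\bigoplus_j\K_j\otimes\cR_{<j}$ whose constant term lies in $\V$. This is a graded subalgebra complementary to $\W'$.

Let $\G$ be the subalgebra generated by the first layer of $\widehat\G$. It is stratified. For $x\in\K_j$, the element $x\otimes\xi_\emptyset^{j-1}$ has degree one, and $\partial_0^{j-1}$ maps it to $(j-1)!\,x$. Hence $\G\supset\A\times\K$, and $\V'=\widehat\V\cap\G$ is complementary to $\W'$ in $\G$. If $(\W,\V)$ is given by rational data, then $\G$, $\W'$ and $\V'$ are computed by linear algebra over $\mathbb Q$.

It suffices to prove the last assertion of the theorem in $\widehat\G$. We fix an intrinsic Lipschitz map $\phi$ from a connected open subset of $\W'$ to $\widehat\V$. After a left translation we may assume that its graph $\Gamma$ contains $0$. We must show that $\Gamma\subset\A\times\K$.

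\subsection{Rigid modules}
Let $y:\widehat\G\to\A$ be the projection, which is a homomorphism vanishing on $\widehat\V$. Let $E$ be a finite dimensional graded $\A$-module with positive degrees. A \emph{field} is a map $u:\Gamma\to E$ such that, locally on $\Gamma$,
\begin{equation}\label{eq:field}
\big|\big(u(q)-e^{y(p)-y(q)}u(p)\big)_j\big|\le Cd(p,q)^j\qquad\text{for all }j .
\end{equation}
We call $E$ \emph{rigid} if $e^{y(p)}u(p)$ is constant for every field $u$.

Rigidity passes to graded submodules, and it is preserved when all degrees are raised by the same amount. If a graded submodule $E'$ and the quotient $E/E'$ are rigid, then so is $E$. Indeed, after subtracting $e^{-y}c$ for a suitable $c\in E$, any field takes values in $E'$.

\begin{lem}\label{lem:F}
Let $F$ be the module with basis $\xi_I$, where now $\xi_I$ has degree $|I|+1$, the operators $\partial_1,\dots,\partial_k$ act as above, and $\partial_0$ acts as zero. Then $F$ is rigid.
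\end{lem}

\begin{proof}
Let $u=\sum u_I\xi_I$ be a field, let $U=u_{\{1,\dots,k\}}$ and let $y'=(y_1,\dots,y_k)$. The component of degree $k+1$ of \eqref{eq:field} reads
\begin{equation}\label{eq:top}
U(q)=\sum_Iu_{I^c}(p)\prod_{i\in I}(-t_i)+O(d(p,q)^{k+1}),\qquad t=y'(q)-y'(p).
\end{equation}
We work over a small box of $\W'$. By \eqref{eq:holder} and \eqref{eq:top}, the function $U\circ\Phi$ is H\"older continuous with exponent $(k+1)/k$ on each slice where $y'$ is constant. So $U$ is a function of $y'$ only.

For small $t\in\operatorname{span}(\partial_1,\dots,\partial_k)$, the point $q=p\,t\,\phi_{p,1}(t)\in\Gamma$ satisfies $y'(q)=y'(p)+t$ and $d(p,q)\le C|t|$. Thus \eqref{eq:top} is an expansion of $U(y'(p)+t)$ with error $O(|t|^{k+1})$. Since $k\ge2$, the second symmetric derivative of the continuous function $U$ vanishes in each variable. Hence $U$ is affine in each variable. It is then a polynomial of degree at most $k$, and the expansion is exact.

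This means that the top component of $e^{-t}e^{y(p)}u(p)$ is the polynomial $U(t)$, for every $p$ over the box. A vector $c\in F$ is determined by the top components of $e^{-t}c$ as $t$ varies. So $e^yu$ is locally constant, and $\Gamma$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:emb}]
We first show that $E^j=\K_j\otimes(\cR_{<j}/\R)$ is rigid. We filter it by the number $l$ of factors, where $1\le l<j$. Up to the grading, the $l$-th quotient is $\K_j\otimes\operatorname{Sym}^lF$, a submodule of $(\K_j\otimes F^{\otimes(l-1)})\otimes F$. The module in parentheses has a graded filtration with trivial one-dimensional quotients. So the tensor product is filtered by copies of $F$. In each copy, with the grading inherited from $\widehat\G$, the vector $\xi_\emptyset$ has degree at least $j-l\ge1$. Lemma~\ref{lem:F} and the properties listed before it show that $E^j$ is rigid.

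Now consider the subalgebras
\[
\mathbb L_j=\K+\bigoplus_{i\ge j}\K_i\otimes\cR_{<i}.
\]
We have $\A\ltimes\mathbb L_2=\widehat\G$ and $\mathbb L_{\iota+1}=\K$. Assume that $\Gamma\subset\A\ltimes\mathbb L_j$. The subspace $\mathbb L_{j+1}$ is an ideal of $\A\ltimes\mathbb L_j$, with quotient $\A\ltimes E^j$, in which $E^j$ is abelian. Write $y(p)u(p)$ for the image of $p\in\Gamma$ in this quotient. The quotient map is a graded homomorphism, hence Lipschitz, and so $u$ is a field. Since $u(0)=0$, rigidity gives $u=0$, that is, $\Gamma\subset\A\ltimes\mathbb L_{j+1}$. By induction $\Gamma\subset\A\times\K$.
\end{proof}

\begin{rem}\label{rem:same}
Since $\V'\cap(\A\times\K)=\V$, the couples $(\W',\V')$ in $\G$ and $(\W',\V)$ in $\A\times\K$ have locally the same intrinsic Lipschitz graphs, up to left translations. So one has the Rademacher property if and only if the other does.
\end{rem}

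\section{Applications to differential operators and Diophantine equations}\label{sect:app}

\subsection{Jets and homogeneous operators}
Let $\mathbb U$ be a homogeneous group with only even degrees, and let $m$ be even. Let $\mathcal J_m$ be the space of complex polynomials on $\mathbb U$ of degree at most $m$. We place the homogeneous polynomials of degree $e$ in the layer $m+1-e$. With the action $\rho(h)p(z)=p(h^{-1}z)$, this is a graded $\mathbb U$-module with only odd degrees. For a left invariant differential operator $D$ we set $\lambda_D(p)=Dp(0)$.

\begin{lem}\label{lem:jet}
Let $J$ be a distribution on $\mathbb U$ with values in $\mathcal J_m$, and let $u=\lambda_1(J)$ be its constant term. Then $\cD J=0$ if and only if $\lambda_D(J)=Du$ for every left invariant $D$ of degree at most $m$. In this case we call $J$ the \emph{jet} of $u$. The same statement holds for smooth vectors of a unitary representation, and every smooth vector has a jet.
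\end{lem}

\begin{proof}
Let $Z\in\mathbb U$ and $D$ be homogeneous. We have $\lambda_D(\rho(Z)p)=-\lambda_{ZD}(p)$, hence
\[
\lambda_D(\nabla J(Z))=Z\lambda_D(J)-\lambda_{ZD}(J).
\]
The functionals $\lambda_D$ with $\deg D=e$ span the dual of the layer $m+1-e$. By parity, the displayed expression is a component of $\cD J$ exactly when $\deg(ZD)\le m$. The equivalence follows by induction on the order of $D$. The jet of a smooth vector $\xi$ is the Taylor polynomial of $z\mapsto\pi(z)\xi$ at $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:univ}]
Doubling all degrees, we may assume that $\mathcal L$ is defined on a group $\mathbb U$ as above and has even degree $m$. Then $\V=\{p\in\mathcal J_m:\lambda_{\mathcal L}(p)=0\}$ is a graded submodule. Let $\K=\mathbb U\ltimes\V$. By Lemma~\ref{lem:jet}, the kernel of $\pi(\cD)$ consists of the jets of the vectors in the kernel of $\pi(\mathcal L)$. By Theorem~\ref{teo:HN}, the couple $(\mathbb U,\V)$ satisfies the Rockland condition if and only if $\mathcal L$ is hypoelliptic. The same is true for $(\A\times\mathbb U,\V)$, because the new equations $\partial_iJ=0$ force the representation to be trivial on $\A$. Theorem~\ref{teo:char} and Remark~\ref{rem:same} conclude the proof.
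\end{proof}

\subsection{A couple attached to a Diophantine system}
By introducing new unknowns for products, we may assume that the system consists of equations of degree at most two,
\[
\sum_{a,b=0}^nc^{\,r}_{ab}x_ax_b=0,\qquad x_0=1,
\]
indexed by $r$, in the unknowns $x=(x_1,\dots,x_n)$. After adding one more unknown, we may also assume that one of the equations is $x_n=0$.

Let $\He^n$ be the Heisenberg algebra with $[X_j,Y_j]=T$. We grade it by $\deg X_j=\deg Y_j=2$ and $\deg T=4$. Set
\[
N_0=-iT,\qquad N_j=-\tfrac12(X_j^2+Y_j^2)-\tfrac12N_0\quad(1\le j\le n).
\]
For $x\in\R^n$, let $D_1(x),\dots,D_L(x)$ be the list of the operators
\[
N_j-x_jN_0\quad(1\le j\le n),\qquad\sum_{a,b=0}^nc^{\,r}_{ab}x_aN_b\quad(\text{all }r).
\]
We can write $D_l(x)=\sum_{a=0}^nx_aD_{l,a}$, where the $D_{l,a}$ are homogeneous of degree $4$.

\begin{lem}\label{lem:dio}
If $x\in\N^n$ solves the system, the operators $D_l(x)$ annihilate a common nonzero smooth vector of a nontrivial irreducible unitary representation. For any other $x\in\R^n$, every continuous $u:\He^n\to\C$ with $|u(z)|\le C\|z\|^5$ and $D_l(x)u=0$ for all $l$ vanishes identically.
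\end{lem}

\begin{proof}
In a nontrivial one-dimensional representation, $N_0$ vanishes and some $N_j$ does not. In the Schr\"odinger representation with $N_0=\lambda\ne0$, the Hermite functions diagonalize the operators $-\frac12(X_j^2+Y_j^2)$, with eigenvalues in $|\lambda|(\N+\frac12)$. So the joint eigenvalues of $(N_1,\dots,N_n)$ are the vectors $\lambda\nu$, where $\nu\in\N^n$ if $\lambda>0$, and $\nu$ has negative integer entries if $\lambda<0$. Such an eigenvector is annihilated by all $D_l(x)$ if and only if $x=\nu$ and $x$ solves the system. The equation $x_n=0$ excludes $\lambda<0$. This proves the first claim.

For any other $x$, Theorem~\ref{teo:HN} shows that $\sum_lD_l(x)^*D_l(x)$ is hypoelliptic. We use the standard Liouville argument, as in \cite{Rot}. By the closed graph theorem, translation and scaling, every homogeneous left invariant $D$ satisfies
\[
|Du(z)|\le C_Dr^{-\deg D}\sup_{\|h\|\le r}|u(zh)|\qquad\text{for all }r>0.
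\]
Letting $r\to\infty$ gives $Du=0$ when $\deg D>5$. So $u$ is a polynomial of degree at most $5$, hence at most $4$ by parity. As $u=O(\|z\|^5)$ at the origin, $u=0$.
\end{proof}

Let $\mathbb S$ be the abelian algebra with basis $S_0,\dots,S_n$ in degree $4$. Let $E=\mathcal J_4\oplus\C^L$, with $\C^L$ in degree $5$. We let $\He^n$ act on $\mathcal J_4$ as above and trivially on $\C^L$, and we set
\[
\rho(S_a)(p,c)=\big(0,(\lambda_{D_{l,a}}(p))_{l\le L}\big).
\]
The map $\rho(S_a)$ sends the layer $1$ to $\C^L$ and vanishes on the other layers. Its products with the maps $\rho(S_b)$ and $\rho(Z)$, $Z\in\He^n$, vanish in both orders. So $E$ is a graded module over $\He^n\times\mathbb S$, and we can define
\begin{equation}\label{eq:K}
\K=(\He^n\times\mathbb S)\ltimes E,\qquad\W=\He^n\times\R S_0,\qquad\V=\R^n\ltimes E,
\end{equation}
where $\R^n=\operatorname{span}(S_1,\dots,S_n)$. As a real Lie algebra, $\K$ has rational structure constants and degrees at most $5$. We apply Theorem~\ref{teo:emb} with $k=4$ and obtain a couple $(\W',\V')$ in a stratified group of step at most $17$.

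\begin{proof}[Proof of Theorem~\ref{teo:und}]
By Remark~\ref{rem:same}, we may work with $(\W',\V)$ in $\A\times\K$. We write the points of $\W'=\A\times\He^n\times\R S_0$ as $w=(y,z,\tau)$. We write a map into $\V$ as $\phi=s\psi$, where $s$ has values in $\R^n$ and $\psi$ has values in $E$. Then
\begin{equation}\label{eq:inc}
\phi_{\Phi(w),1}(h)=\hat s\,\big(\psi(wh)-\rho(h\hat s)^{-1}\psi(w)\big),\qquad\hat s=s(wh)-s(w).
\end{equation}
For $x\in\R^n$, let $E_x$ be the $\W'$-module $E$ on which $\A$ acts trivially, $\He^n$ acts as before, and $S_0$ acts as $\sum_{a=0}^nx_a\rho(S_a)$. Suppose that $s(y,z,\tau)=\tau x$. Then \eqref{eq:inc} shows that $\phi$ is intrinsic Lipschitz if and only if $\psi$ is intrinsic Lipschitz in $\W'\ltimes E_x$. Moreover, the blow-ups of $\phi$ are the products of $\tau x$ and the blow-ups of $\psi$.

\emph{Proof of} (ii). Let $x\in\N^n$ be a solution, and let $\xi$ be the vector given by Lemma~\ref{lem:dio}. We extend the representation trivially to $\W'$ and let $J$ be the jet of $\xi$. The vector $(J,0)$ lies in the kernel of $\pi(\cD)$ for the couple $(\W',E_x)$. Indeed, the equations along $\He^n$ hold by Lemma~\ref{lem:jet}, those along $\A$ are trivial, and those along $S_0$ reduce to $\pi(D_l(x))\xi=0$. Proposition~\ref{prop:weier} gives an intrinsic Lipschitz map $\psi:\W'\to E_x$ whose blow-ups converge nowhere. Then $\phi=(\tau x)\psi$ is intrinsic Lipschitz and nowhere intrinsically differentiable.

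\emph{Proof of} (i). Let $\phi=s\psi$ be intrinsic Lipschitz on an open set, with any constant. By \eqref{eq:inc}, $|s(wh)-s(w)|\le C\|h\|^4$. So $s$ is annihilated by $\A$, by all $X_j$ and $Y_j$, and hence by $T$. Locally it is a Lipschitz function of $\tau$ alone. Therefore the derivative $x=\partial_\tau s(w)$ exists at almost every $w$. We show that $\phi$ is intrinsically differentiable at each such point.

Any limit of a sequence of blow-ups at $w$ has the form $(\tau x)\psi_\infty$, where $\psi_\infty=(J,c):\W'\to E_x$ is intrinsic Lipschitz and vanishes at $0$. For $Z\in\W'$ of degree $i$ we have $|(\Delta_{tZ}\psi_\infty)_j|\le C|t|^{j/i}$. Dividing by $t$ gives $(\nabla\psi_\infty)^+=0$. Let $u$ be the constant term of $J$. Both $u$ and $c$ lie in degree $5$, so we obtain the following facts:
\begin{itemize}
\item $u$ depends only on $z$, and $c$ depends only on $\tau$;
\item $J$ is the jet of $u$, by Lemma~\ref{lem:jet};
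\item $\partial_\tau c_l=-\lambda_{D_l(x)}(J)=-D_l(x)u$.
\end{itemize}
It follows that the continuous function $\lambda_{D_l(x)}(J)$ is constant. It vanishes at the origin, so $D_l(x)u=0$ for all $l$. Also $|u(z)|\le C\|z\|^5$. Since the system has no solution over $\N$, Lemma~\ref{lem:dio} gives $u=0$. Hence $J=0$ and $c=0$.

So the blow-ups at $w$ have the single limit point $(y,z,\tau)\mapsto\tau x$, whose graph is a homogeneous subgroup. By precompactness they converge to it, which proves (i).

An algorithm deciding the Rademacher property would now decide the solvability of Diophantine equations over $\N$. This is impossible by the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Dav}.
\end{proof}

The statement about ZFC in the introduction follows in the usual way. If ZFC is consistent, some Diophantine equation has no solution although ZFC does not prove this fact, see \cite{Dav}. The proof of Theorem~\ref{teo:und} is carried out in ZFC, so the associated couple has the Rademacher property and ZFC does not prove it.

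\begin{rem}\label{rem:small}
Suppose that the system has a solution over $\N$, but that $x=0$ is not a solution. Then the couple \eqref{eq:K} satisfies the Rockland condition. Indeed, let $(s,J,c)$ lie in the kernel of $\pi(\cD)$. Then $s$ is invariant, so $s=0$. Also $J$ is the jet of a vector $u$ with $\pi(S_0)u=0$, the vector $c$ is invariant under $\He^n$, and $\pi(S_0)c_l=-\pi(D_l(0))u$. If $\pi$ is nontrivial on $\He^n$, then $c=0$, and $u=0$ by the proof of Lemma~\ref{lem:dio}. Otherwise $\pi(S_0)$ is a nonzero scalar, so $u=0$ and then $c=0$. On the other hand, the proof of (ii) applies to this couple and shows that the Rademacher property fails. Thus the smallness assumption in Theorem~\ref{teo:rad} cannot be removed.
\end{rem}

\end{document}
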